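\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{RNC Algorithms for Sampling Perfect Matchings in\\ Planar and One-Crossing-Minor-Free Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2021, Anari, Hu, Saberi, and Schild asked whether the combinatorial structures that determinants count in NC can also be sampled in RNC. For perfect matchings of planar graphs, the best parallel time known to us has been $\tilde O(n^{1/4})$, even when the graph is bipartite. We settle the bipartite case of this question; the nonbipartite case remains open. Allowing arbitrary weights written in binary, we obtain RNC algorithms for the following problems:
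\begin{itemize}\itemsep 0pt
\item Sampling a perfect matching of a bipartite planar graph, and hence a domino or lozenge tiling of any region.
\item Sampling a perfect matching of a bipartite graph that excludes a fixed one-crossing minor, such as $K_{3,3}$ or $K_5$.
\item Sampling from the zero-field ferromagnetic Ising model on a planar graph, at any temperature.
\end{itemize}
Our main tool is an algorithmic form of a correspondence, due to Kenyon and Sheffield, between matchings and directed spanning trees. The extension to one-crossing-minor-free graphs uses a version of the matching-mimicking networks of Eppstein and Vazirani that preserves probabilities.
\end{abstract}

\section{Introduction}

The standard reduction from sampling to counting~\cite{JVV} makes its random choices one after another, so a fast parallel counting algorithm need not give a fast parallel sampler. Anari, Hu, Saberi, and Schild~\cite{AHSS} drew attention to four structures that can be counted in NC by determinants: arborescences, directed Eulerian tours, determinantal point processes, and planar perfect matchings. They asked for RNC samplers and gave one for arborescences. Samplers for Eulerian tours and symmetric determinantal processes followed~\cite{AHL}. For planar perfect matchings the parallel time has fallen from $\tilde O(n^{1/2})$ to $\tilde O(n^{1/4})$~\cite{ABTV,AGR,Auto}, but has remained polynomial.

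In this paper we reduce it to polylogarithmic for every bipartite planar graph. This is the setting of the classical dimer model, and it includes tilings of regions with any number of holes. We then extend the result to bipartite $H$-minor-free graphs, where $H$ is any fixed graph that can be drawn with one crossing. Such graphs may have linear genus and need not have a Pfaffian orientation. Finally, we sample from the ferromagnetic Ising model on every planar graph, with no restriction on the degrees or on the strengths of the couplings.

We do not resolve the question for nonbipartite planar graphs.

\subsection{Technical ideas}

To find a perfect matching in parallel, Eppstein and Vazirani~\cite{EV} replace a subgraph attached at a few terminals by a small \emph{matching-mimicking network} that can cover the same subsets of terminals. They solve the simplified instance and then undo the replacements. For sampling in one-crossing-minor-free graphs, the replacement must also preserve the total weight with which each subset is covered.

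One step of our planar algorithm resembles such a replacement, with a random choice among networks. Consider a vertex with three edges of weights $p+q$, $p$, and $q$. It is mimicked by a choice between two paths, each obtained by deleting one of the two lighter edges. One linear-algebra computation rescales the weights of a bipartite graph so that all degree-three vertices of one color have this form at once. In the plane, Euler's formula then shows that the choices leaving a perfect matching are exactly the arborescences of a directed graph on the faces. These can be sampled by the algorithm of~\cite{AHSS}.

The existence of such a correspondence is a theorem of Kenyon and Sheffield~\cite{KS}, who obtained it, under nondegeneracy assumptions, from tilings by convex polygons. We give a short combinatorial derivation and show how to bring any input into the required form in RNC. We are not aware of an earlier use of the correspondence for parallel sampling.

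For one-crossing-minor-free graphs we follow the heavy-path scheme of~\cite{EV}, with mimicking networks that preserve weights, planarity, and the bipartition. For the Ising model we use a known four-terminal network~\cite{Dub,BdT}, which represents the \emph{product} of two independent configurations by a bipartite matching. Conditioning on this product doubles the surviving couplings, as is familiar from two-replica arguments. We repeat this step logarithmically many times, until the model freezes.

\subsection{History and related results}

Kasteleyn's method~\cite{Kas} and parallel determinant algorithms~\cite{Csa} count planar perfect matchings in NC. Finding one in NC took longer: Miller and Naor~\cite{MN} solved the bipartite case, and Anari and Vazirani~\cite{AV} and Sankowski~\cite{San} the general planar case. Recently Chatterjee, Ghosh, Gurjar, Raj, and Thierauf~\cite{CGGRT} placed all of bipartite matching in NC. None of these search algorithms samples from the Gibbs distribution. Sequential sampling of planar matchings by determinants was studied by Wilson~\cite{Wil}.

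Previous parallel samplers for planar matchings first sample the matching at a separator of size $O(\sqrt n)$ and then recurse. Treating the separator sequentially takes time $\tilde O(n^{1/2})$~\cite{ABTV}. Faster general reductions from sampling to counting improve this to $\tilde O(n^{1/3})$~\cite{AGR} and $\tilde O(n^{1/4})$~\cite{Auto}. The special graphs covered by Temperley's bijection and its extension~\cite{KPW} reduce directly to arborescences. The RNC samplers for the Ising model that we know of assume weak couplings or an external field~\cite{LY,CLYZ}.

Weighted gadgets for counting matchings are the matchgates of Valiant~\cite{Val}. Straub, Thierauf, and Wagner~\cite{STW} and Curticapean~\cite{Cur} used them to count perfect matchings in one-crossing-minor-free graphs.

\section{Weighted Matching-Mimicking Networks}

A \emph{network} is a loopless graph, possibly with parallel edges, with a nonnegative rational weight $\lambda(e)$ on each edge. The weight $\lambda(M)$ of a matching is the product of its edge weights. We write $Z(G)$ for the total weight of the perfect matchings of $G$. When $Z(G)>0$, the distribution $\mu_G$ gives each perfect matching $M$ probability $\lambda(M)/Z(G)$. Bipartite networks come with a proper coloring in black and white.

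\begin{definition}
A family of distributions can be \emph{sampled in RNC} if there is a randomized algorithm with the following guarantee. Given an instance of bit length $N$ and $0<\varepsilon<1$, it uses $(N/\varepsilon)^{O(1)}$ processors and time $\log^{O(1)}(N/\varepsilon)$, and its output is within total variation distance $\varepsilon$ of the required distribution.
\end{definition}

The errors of successive calls to such algorithms at most add. When an algorithm makes polynomially many calls, or choices from explicitly weighted lists, we may therefore analyze it as though they were exact. We also use the following elementary bound: if the ratio between two unnormalized weight functions always lies in $[\gamma c,c]$ for some $c>0$, their distributions are within distance $1-\gamma$.

Determinants, spanning trees, planar embeddings, and $Z(G)$ for planar networks can all be computed in NC~\cite{Csa,JS,Kas}. An \emph{arborescence} toward a vertex $f_0$ of a digraph consists of one outgoing arc from every other vertex, such that following these arcs always leads to $f_0$.

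\begin{theorem}[Anari, Hu, Saberi, and Schild~\cite{AHSS}]\label{thm:arb}
In a digraph with positive rational arc weights that has an arborescence toward $f_0$, such an arborescence can be sampled in RNC with probability proportional to the product of its arc weights.
\end{theorem}

\begin{definition}
Let $P$ be a network with a set $T$ of terminal vertices. Its \emph{signature} assigns to each $U\subseteq T$ the number $Z_P(U)=Z(P-(T\setminus U))$. This is the total weight of the matchings that cover all nonterminals and exactly the terminals in $U$. A network with the same terminals \emph{mimics} $P$ if it has the same signature. Several such networks \emph{jointly mimic} $P$ if their signatures sum to that of $P$.
\end{definition}

\begin{lemma}\label{lem:replace}
Let $G$ be the union of edge-disjoint networks $P$ and $Q$ whose common vertices are $T$, and let $P'$ mimic $P$. Then $Z(P'\cup Q)=Z(G)$. If this number is positive, the following procedure samples from $\mu_G$. Draw a matching from $\mu_{P'\cup Q}$, let $U$ be the set of terminals it covers within $P'$, and replace its edges in $P'$ by a sample from $\mu_{P-(T\setminus U)}$.
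\end{lemma}

\begin{proof}
Classifying perfect matchings by $U$ gives $Z(G)=\sum_U Z_P(U)\,Z(Q-U)$. The joint distribution of $U$ and the part of the matching in $Q$ depends on $P$ only through its signature. Given these, the part in $P$ has distribution $\mu_{P-(T\setminus U)}$.
\end{proof}

\begin{lemma}\label{lem:forest}
Every bipartite network with at most three terminals is mimicked by a properly colored forest on at most eight vertices, in which the terminals keep their colors and have degree at most one. The forest can be read off from the signature and the terminal colors.
\end{lemma}

\begin{proof}
Let $T_\bullet$ and $T_\circ$ be the black and white terminals. A matching covers equally many vertices of each color, so $|U\cap T_\circ|-|U\cap T_\bullet|$ is the same for all $U$ with $Z_P(U)>0$. Hence so is $j=|U\mathbin{\triangle}T_\bullet|$; put $j=0$ if there is no such $U$. Since $|U\mathbin{\triangle}T_\circ|=|T|-j$ and $|T|\le3$, we may exchange the colors if necessary so that $j\le1$.

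Join each black terminal $t$ to a new white vertex $t'$ by an edge of weight one. For a white terminal put $t'=t$. If $j=0$, add a separate edge of weight $Z_P(T_\bullet)$ between two new vertices. The only set that can then be covered is $T_\bullet$, and it has the right weight. If $j=1$, add a black vertex and join it to each $t'$ by an edge of weight $Z_P(T_\bullet\mathbin{\triangle}\{t\})$. Using the edge to $t'$ forces the covered set to be $T_\bullet\mathbin{\triangle}\{t\}$.
\end{proof}

We need three further replacements, each verified by listing its matchings.

\begin{observation}\label{obs:gadgets}\leavevmode
\begin{enumerate}\itemsep 0pt
\item[(a)] A black vertex with edges $e_1,\dots,e_d$ in cyclic order can be replaced by a path $b_1w_1b_2\cdots w_{d-1}b_d$ of unit-weight edges, with $e_i$ attached to the black vertex $b_i$. This preserves planarity and gives a weight-preserving bijection on perfect matchings.
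\item[(b)] A claw with center $b$ and edges of weights $p+q,p,q$ to terminals $x,y,z$ is jointly mimicked by two networks: the path $xby$ with both weights $p$, and the path $xbz$ with both weights $q$.
\item[(c)] Consider a four-cycle of terminals with edge weights $\alpha,\beta,\alpha,\beta$, where $\alpha^2+\beta^2=1$. Its signature is $1$ on the empty set and on the full set, equals the weight of an edge on the two ends of that edge, and is zero otherwise.
\end{enumerate}
\end{observation}

\section{Balanced Networks and Arborescences}\label{sec:balanced}

We now identify networks in which replacement (b) can be made at every black vertex of degree three simultaneously. A \emph{corner} of a plane graph is the angle between two consecutive edges at a vertex.

\begin{definition}
A \emph{balanced network} is a connected plane bipartite network $G$ with black vertices $B$, white vertices $W$, edges $E$, positive weights $\lambda$, signs $s\colon E\to\{\pm1\}$, and a white \emph{root} $r$ on the outer face $f_0$, such that:
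\begin{enumerate}\itemsep 0pt
\item $|W|=|B|+1$, and every black vertex has degree two or three.
\item If the boundary walk of a bounded face has length $2\ell$, the product of the signs along the walk is $(-1)^{\ell+1}$. An edge traversed twice is counted twice.
\item At every black vertex $b$, we have $\sum_{e\ni b}s(e)\lambda(e)=0$.
\end{enumerate}
\end{definition}

At a black vertex of degree two, the edges have opposite signs and equal weights. At a black vertex of degree three, two edges have the same sign. We call them \emph{light}, and we call the corner between them a \emph{light corner}. The third edge is \emph{heavy}; its weight is the sum of the other two.

\begin{lemma}\label{lem:corners}
In a balanced network, each bounded face contains exactly one light corner, and the outer face contains none.
\end{lemma}

\begin{proof}
A bounded face with a boundary walk of length $2\ell$ has $\ell$ corners at black vertices. These divide the steps of the walk into consecutive pairs. The two signs of a pair have product $+1$ at a light corner and $-1$ at any other black corner. If $k$ of the corners are light, then $(-1)^{\ell-k}=(-1)^{\ell+1}$, so $k$ is odd and in particular positive.

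The total number of light corners is $\sum_b(\deg b-2)=|E|-2|B|$. By Euler's formula, the number of bounded faces is $|E|-|B|-|W|+1=|E|-2|B|$ as well. The claim follows.
\end{proof}

\begin{definition}
A \emph{pruning} of a balanced network is a spanning subgraph obtained by deleting one light edge at each black vertex of degree three. Its weight is the product of the weights of the retained light edges.

The \emph{face digraph} has one vertex for each face and one arc for each light edge $e$. The arc starts at the face containing the light corner of $e$ and crosses $e$ to the face on its other side, which may be the same face. Its weight is that of the \emph{other} light edge at this corner.
\end{definition}

By Lemma~\ref{lem:corners}, prunings correspond bijectively to choices of one outgoing arc from every bounded face: a chosen arc crosses a deleted edge. This correspondence preserves weights.

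\begin{lemma}\label{lem:prune}
Let $R$ be a pruning.
\begin{enumerate}\itemsep 0pt
\item[(a)] $R$ is a tree if and only if its arcs form an arborescence toward $f_0$.
\item[(b)] If $R$ is a tree, then $R-r$ has exactly one perfect matching. It matches each black vertex to its child when $R$ is rooted at $r$.
\item[(c)] If $R$ is not a tree, then $R-r$ has no perfect matching.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By planar duality, $R$ is a spanning tree exactly when the deleted edges form a spanning tree of the dual graph. A set consisting of one arc out of every vertex except $f_0$ forms an undirected spanning tree exactly when it is an arborescence toward $f_0$.

(b) Every black vertex has degree two in $R$, so it has one child. Every white vertex other than $r$ has one parent. This gives a perfect matching, and a forest has at most one.

(c) The graph $R$ has $2|B|=|B|+|W|-1$ edges and is not a tree, so it contains a cycle $C$. Let $n_\bullet$, $n_\circ$, $m$, and $\phi$ count the black vertices, white vertices, edges, and faces of $G$ strictly inside $C$. Together with $C$, the part of $G$ inside $C$ is connected, so Euler's formula gives
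\[
\phi=m-n_\bullet-n_\circ+1 .
\]
By Lemma~\ref{lem:corners}, $\phi$ is also the number of light corners inside $C$. A black vertex $b$ strictly inside contributes $\deg b-2$ of them. A black vertex on $C$ has both of its retained edges on $C$. If it has a third edge, that edge is light, and the light corner lies on the same side of $C$ as that edge. Thus a black vertex on $C$ contributes as many light corners inside $C$ as it has edges inside $C$. Every edge has exactly one black end, so summing gives
\[
\phi=m-2n_\bullet .
\]
Consequently $n_\circ=n_\bullet+1$.

The root lies on the outer face, so it is not strictly inside $C$. A perfect matching of $R-r$ would therefore cover all $n_\circ$ inner white vertices. It could match them only to inner black vertices, because the black vertices on $C$ have no other edges in $R$. There are too few of these.
\end{proof}

\begin{lemma}\label{lem:exact}
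Let $G$ be a balanced network with $Z(G-r)>0$. Draw an arborescence of its face digraph toward $f_0$, with probability proportional to its weight. The matching obtained from it by Lemma~\ref{lem:prune} has distribution $\mu_{G-r}$.
\end{lemma}

\begin{proof}
Fix a perfect matching $M$ of $G-r$. By Lemma~\ref{lem:prune}, the arborescences that produce $M$ correspond exactly to the prunings that contain $M$. The total weight of these prunings is a product over the black vertices of degree three. Where $M$ uses a light edge, that edge must be retained, and the factor is its weight. Where $M$ uses the heavy edge, either light edge may be retained, and the factor is the sum of their weights, which is the weight of the heavy edge. This is Observation~\ref{obs:gadgets}(b).

The total is thus $\lambda(M)$ divided by the weights that $M$ uses at the black vertices of degree two. Both edges at such a vertex have the same weight, so the divisor does not depend on $M$.
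\end{proof}

\section{Planar Sampling Algorithm}

Given a bipartite planar network with $Z>0$, we sample a perfect matching as follows.

\begin{enumerate}
\item Delete the edges of weight zero and find a planar embedding. Use Observation~\ref{obs:gadgets}(a) to make all black degrees at most three. Let $n$ be the resulting number of vertices.
\item Delete every edge $bw$ that lies in no perfect matching, by testing whether $Z$ vanishes after the removal of $b$ and $w$.
\item Let $L=\lceil4n^2/\varepsilon\rceil$. Multiply each weight $\lambda(e)$ by $1+\rho_e/L^2$, where the $\rho_e$ are independent and uniform in $\{1,\dots,L\}$.
\item In parallel, for each connected component $G$:
\begin{enumerate}
\item Fix a black vertex $b_0$. Choose an edge $e=b_0r$ at $b_0$ with probability $\lambda(e)Z(G-b_0-r)/Z(G)$, and put it in the matching. If $G$ has only two vertices, stop.
\item Let $G'=G-b_0$, and take the face that contained $b_0$ as its outer face. Reweight $G'$ into a balanced network with root $r$, by Lemma~\ref{lem:balance} below. If this fails, output failure.
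\item Sample an arborescence of the face digraph by Theorem~\ref{thm:arb}, and add the corresponding matching of $G'-r$.
\end{enumerate}
\item Undo the replacements of step 1.
\end{enumerate}

Step 3 is needed only to avoid accidental cancellations in step 4(b).

\begin{lemma}\label{lem:balance}
With probability at least $1-n^2/L$ over step 3, every network $G'$ in step 4(b) can be given signs and new weights that make it balanced without changing $\mu_{G'-r}$. They can be computed in NC.
\end{lemma}

\begin{proof}
The component $G$ is connected and bipartite, and each of its edges lies in a perfect matching. In such a graph, removing any one black vertex and any one white vertex leaves a graph with a perfect matching~\cite[Theorem 4.1.1]{LP}. So $G'-w$ has a perfect matching for every white vertex $w$.

It follows that each black vertex of $G'$ has at least two neighbors, and hence degree two or three. It also follows that $G'$ is connected. Indeed, every component contains a white vertex $w$; that component must have one surplus white vertex, and the whole of $G'$ has a surplus of only one. The root $r$ was adjacent to $b_0$, so it lies on the outer face.

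To choose signs, take a spanning tree of the dual of $G'$, rooted at the outer face. Let $2\ell(f)$ be the length of the boundary walk of a face $f$. To the edge crossed in going from a bounded face $f$ to its parent, give the sign $\prod(-1)^{\ell(f')+1}$, where $f'$ ranges over $f$ and its descendants. Give all other edges the sign $+1$. Around $f$, the contributions of its proper descendants cancel, so condition 2 holds. These are the usual Kasteleyn signs.

Let $K$ be the $|B|\times(|B|+1)$ matrix whose entry $K(b,w)$ is the sum of $s(e)\lambda(e)$ over the edges $e$ joining $b$ and $w$. Number the white vertices $w_1,w_2,\dots$, and let $g(w_j)$ be $(-1)^j$ times the determinant of $K$ with column $j$ removed. Cofactor expansion gives $Kg=0$.

As a polynomial in the edge weights, $g(w)$ has one monomial, with coefficient $\pm1$, for each perfect matching of $G'-w$. It is therefore a nonzero polynomial of degree at most $n$ in the variables $\rho_e$. By the Schwartz--Zippel lemma it vanishes with probability at most $n/L$. So, with probability at least $1-n^2/L$, no $g(w)$ vanishes in any component. In that case, for each edge $e$ with white end $w$, set
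\[
\lambda'(e)=\lambda(e)\,|g(w)|,\qquad s'(e)=s(e)\operatorname{sign} g(w).
\]
Condition 3 for $\lambda'$ and $s'$ is the equation $Kg=0$. Condition 2 persists, because each visit of a boundary walk to $w$ involves two steps incident with $w$. Every perfect matching of $G'-r$ has its weight multiplied by the same number, $\prod_{w\ne r}|g(w)|$.

The construction uses only a spanning tree, products over subtrees, and determinants, so it is in NC. The new weights have polynomial bit length.
\end{proof}

\begin{theorem}\label{thm:planar}
For bipartite planar networks $G$ with $Z(G)>0$, the distribution $\mu_G$ can be sampled in RNC.
\end{theorem}

\begin{proof}
Steps 1, 2, and 5 do not change the distribution being sampled. Step 3 multiplies the weight of each matching by a factor between $1$ and $(1+1/L)^n$, so it changes the distribution by at most $n/L$. Step 4(b) fails with probability at most $n^2/L$. These two errors total at most $\varepsilon/2$.

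Otherwise, step 4(a) draws the edge at $b_0$ from its correct marginal. Step 4(c) draws the rest of the component's matching from the correct conditional distribution, by Lemma~\ref{lem:exact}. Different components are independent. We divide the remaining error $\varepsilon/2$ among the random choices and the calls to Theorem~\ref{thm:arb}. The algorithm has a constant number of stages, each in RNC.
\end{proof}

\section{One-Crossing-Minor-Free Sampling Algorithm}

Fix a graph $H$ that can be drawn with at most one crossing. In a tree decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a bag is the subgraph it induces, with each of its adhesion sets completed to a clique. We use the parallel version, due to Eppstein and Vazirani, of a structure theorem of Robertson and Seymour~\cite{RS}.

\begin{theorem}[{\cite[Section 3]{EV}}]\label{thm:decomp}
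There is a constant $\kappa$, depending on $H$, such that a tree decomposition with the following properties can be found in NC for every $H$-minor-free graph. All adhesion sets have at most three vertices. Each torso either has treewidth at most $\kappa$, or has a planar embedding in which each of its three-vertex adhesion sets bounds a face.
\end{theorem}

For networks of bounded treewidth, counting is in NC and sampling is in RNC. To see this, take a binary tree decomposition of bounded width and logarithmic depth~\cite{BH}, compute signatures from the leaves up, and sample from the root down.

Let $G$ be a bipartite $H$-minor-free network. We clear denominators, so that its weights are integers, and root the decomposition of Theorem~\ref{thm:decomp}. For a node $t$, let $S_t$ be the adhesion set between $t$ and its parent; at the root it is empty. Assign each edge to the highest node whose bag contains both its ends. Let $G_t$ consist of the vertices in the bags of the subtree at $t$ and the edges assigned to that subtree. Its terminals are $S_t$, and we write $Z_t$ for its signature.

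Call one child of each nonleaf node \emph{heavy}, choosing a child with the most descendants. The edges to heavy children partition the nodes into \emph{heavy paths}, each ending at a leaf. A path whose top node has $k$ descendants, itself included, has \emph{rank} $\lfloor\log_2k\rfloor$. The path of a nonheavy child has smaller rank than the path of its parent. The paths and their ranks can be found in NC~\cite{EV}.

We first process the ranks in increasing order. All paths of one rank are handled in parallel, as follows.

\begin{enumerate}
\item At each node $t$ of the path, group the nonheavy children $c$ according to their adhesion sets $S_c$. The signatures of these children are already known. The signature of the union of the networks $G_c$ in one group is their product under the associative operation
\[
(Y*Y')(U)=\sum_{U'\subseteq U}Y(U')\,Y'(U\setminus U').
\]
Compute it using a balanced binary tree, and store the intermediate products.
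\item Form a \emph{local network} $L_t$ from the bag of $t$, the edges assigned to $t$, and one forest from Lemma~\ref{lem:forest} mimicking each group.
\item If $t$ has heavy child $c$, compute a \emph{transfer matrix} with rows $U\subseteq S_t$ and columns $U'\subseteq S_c$:
\[
A_t(U,U')=\begin{cases}Z\bigl(L_t-((S_t\setminus U)\cup U')\bigr)&\text{if }U'\cap S_t\subseteq U,\\0&\text{otherwise.}\end{cases}
\]
At a leaf use the same formula, with the single column $U'=\emptyset$.
\item Multiply the matrices along the path, from top to bottom, using a balanced binary tree. Store the intermediate products.
\end{enumerate}

\begin{lemma}\label{lem:up}
Every local network is bipartite, and is either planar or of bounded treewidth. The product in step 4 is the signature of the top node of the path. The whole computation is in NC.
\end{lemma}

\begin{proof}
The forests respect the colors of their terminals, so $L_t$ is bipartite. Each forest has at most eight vertices and is attached at a clique of the torso. Thus, if the torso has treewidth at most $\kappa$, then $L_t$ has treewidth at most $\max(\kappa,7)$.

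Suppose instead that the torso is planar. The terminals of a forest have degree at most one. We can therefore draw a forest with at most two terminals close to the corresponding vertex or edge of the torso, or anywhere if it has none. A forest with three terminals can be drawn inside the face that they bound. There is only one forest for each adhesion set, so no crossings arise.

Consider the matchings counted by $Z_t(U)$. Classify them by the subset $U'\subseteq S_c$ that they cover within $G_c$, where $c$ is the heavy child. A terminal of $G_t$ outside $U$ cannot belong to $U'$. By Lemma~\ref{lem:replace}, the remaining parts of these matchings have total weight $A_t(U,U')$. Hence
\begin{equation}\label{eq:transfer}
Z_t(U)=\sum_{U'}A_t(U,U')\,Z_c(U'),
\end{equation}
and iterating this identity along the path proves the second claim.

Each matrix has at most $64$ entries, and each entry is computable in NC. There are $O(\log n)$ ranks, where $n=|V(G)|$. Every stored number is the total weight of some set of matchings of $G$. It is therefore an integer no larger than $\prod_e(1+\lambda(e))$, and has polynomial bit length.
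\end{proof}

\begin{theorem}\label{thm:onecrossing}
For bipartite $H$-minor-free networks $G$ with $Z(G)>0$, the distribution $\mu_G$ can be sampled in RNC.
\end{theorem}

\begin{proof}
After the computation above, we process the ranks in decreasing order. For each node $t$ we choose the set $U_t\subseteq S_t$ of terminals that the matching covers within $G_t$. At the root this set is empty. When a path is processed, the set for its top node has already been chosen.

We choose the other sets on the path by descending its tree of matrix products. Suppose that a stored product $AA'$ has been assigned row $U$ and column $U''$. We choose the middle index $U'$ with probability proportional to $A(U,U')A'(U',U'')$, and continue in both factors in parallel. By~\eqref{eq:transfer}, this gives the sets on the path their correct joint distribution, conditional on the set at the top.

Given these sets, the matchings at different nodes of the path are independent. At each node $t$ we sample a perfect matching of $L_t-((S_t\setminus U_t)\cup U_c)$, where $c$ is the heavy child and $U_c=\emptyset$ at a leaf. By Lemma~\ref{lem:up}, either Theorem~\ref{thm:planar} or the bounded-treewidth sampler applies. We output the sampled edges that belong to $G$.

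Each forest in $L_t$ now covers some set $U$ of its terminals. We distribute $U$ among the children in its group by descending the tree of products from step 1. At a product $Y*Y'$, we choose $U'\subseteq U$ with probability proportional to $Y(U')Y'(U\setminus U')$. This supplies the sets for the top nodes of the lower paths. By Lemma~\ref{lem:replace}, sampling within those subtrees undoes the replacements with the correct distribution.

Each of the $O(\log n)$ ranks takes polylogarithmic time, and there are polynomially many random choices in all.
\end{proof}

\section{Ising Sampling Algorithm}

\begin{definition}
Let $G=(V,E)$ be a graph with rational parameters $0<x_e\le1$. Its zero-field ferromagnetic \emph{Ising distribution} on spin configurations $\sigma\in\{\pm1\}^V$ is
\[
\pi(\sigma)\ \propto\prod_{uv\in E\,:\ \sigma_u\ne\sigma_v}x_{uv}.
\]
The \emph{overlap} of two independent samples $\sigma,\sigma'$ is the configuration $\tau_v=\sigma_v\sigma'_v$. We write $D(\tau)$ for the set of edges whose ends have different values of $\tau$.
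\end{definition}

In the usual notation, $x_e=\exp(-2J_e)$ for a coupling $J_e\ge0$. The joint weight of $(\sigma,\tau)$ is
\begin{equation}\label{eq:joint}
\prod_{e\in D(\tau)}x_e\ \prod_{uv\notin D(\tau)\,:\ \sigma_u\ne\sigma_v}x_{uv}^2 .
\end{equation}
Thus, conditional on $\tau$, the configuration $\sigma$ has the Ising distribution of $G-D(\tau)$ with squared parameters.

The representation of the overlap in the next proof is due to Dub\'edat~\cite{Dub} and to Boutillier and de Tili\`ere~\cite{BdT}. We include the derivation for completeness.

\begin{lemma}\label{lem:overlap}
If $G$ is planar and all $x_e<1$, its overlap can be sampled in RNC.
\end{lemma}

\begin{proof}
We treat the components separately, and assume that $G$ is a connected plane graph with at least one edge. Put
\[
\alpha_e=\frac{2x_e}{1+x_e^2},\qquad \beta_e=\frac{1-x_e^2}{1+x_e^2},
\]
so that $\alpha_e^2+\beta_e^2=1$. Divide the factor of each edge $e=uv$ in~\eqref{eq:joint} by $(1+x_e^2)/2$. It becomes $\alpha_e$ if $e\in D(\tau)$, and $1+\beta_e\sigma_u\sigma_v$ otherwise. Expanding the product and summing over $\sigma$ shows that the probability of $\tau$ is proportional to
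\[
\prod_{e\in D(\tau)}\alpha_e\ \sum_{F}\ \prod_{e\in F}\beta_e ,
\]
where $F$ ranges over the subsets of $E\setminus D(\tau)$ in which all degrees are even.

An edge set with even degrees is the set of edges across which some labeling $\eta$ of the faces by $\pm1$ changes, and it determines $\eta$ up to a global sign. So $\tau$ is a marginal of a distribution on pairs $(\tau,\eta)$ whose weight is a product over the edges. An edge contributes $1$ if neither label changes there, $\alpha_e$ if only $\tau$ changes, $\beta_e$ if only $\eta$ changes, and $0$ if both change.

Give a corner at vertex $v$ in face $f$ the label $y=\tau_v\eta_f$. The corners are the edges of a connected plane graph on the vertices and faces of $G$, which has one four-sided face around each edge of $G$. Hence a labeling of the corners arises in this way exactly when the four labels around each edge have product $+1$. It then arises from exactly two pairs $(\tau,\eta)$. In terms of these four labels, the edge $e$ contributes:
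\begin{itemize}\itemsep 0pt
\item $1$ if all are equal;
\item $\alpha_e$ if the two at one end of $e$ are $+1$ and the two at the other end are $-1$;
\item $\beta_e$ if the two on one side of $e$ are $+1$ and the two on the other side are $-1$;
\item $0$ for every other pattern.
\end{itemize}

This is the signature in Observation~\ref{obs:gadgets}(c), with $-1$ marking a covered terminal. Accordingly, build a network $Q$ as follows. Draw a small four-cycle around the midpoint of each edge $e$, with one vertex for each choice of an end and a side of $e$. Give weight $\alpha_e$ to the cycle edges joining two vertices for the same end, and $\beta_e$ to the other two. Each corner of $G$ is now represented by two vertices, one for each of the edge-ends that bound it. Join these by a \emph{link} of weight one, drawn through the corner.

The network $Q$ is planar. Color a vertex black if its corner follows its edge-end in clockwise order, and white if it precedes it. This coloring alternates around each four-cycle and across each link, so $Q$ is bipartite.

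Sample a perfect matching of $Q$ by Theorem~\ref{thm:planar}, and label a corner $+1$ exactly when its link is used. By Observation~\ref{obs:gadgets}(c), these labels have the distribution described above. For each edge $uv$, the value $\tau_u\tau_v$ is the product of the two labels on one side of $uv$. We recover $\tau$ by giving one vertex a uniform sign and multiplying along a spanning tree.
\end{proof}

To sample from $\pi$ on a planar graph with $n$ vertices and $m\ge1$ edges, put $\delta=\varepsilon/(3m)$ and proceed as follows.

\begin{enumerate}
\item Delete every edge with $x_e>1-\delta$.
\item Let $k$ be the least integer with $2^k\ge(n+3/\varepsilon)/\delta$. Repeat $k$ times: sample the overlap $\tau$ of the current model, delete the edges of $D(\tau)$, and square the remaining parameters.
\item Give each component of the remaining graph an independent uniform spin.
\end{enumerate}

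\begin{theorem}\label{thm:ising}
The zero-field ferromagnetic Ising distribution of a planar graph can be sampled in RNC.
\end{theorem}

\begin{proof}
Step 1 changes the weights of configurations by factors between $1$ and $(1-\delta)^{-m}$. It therefore changes the distribution by at most $m\delta=\varepsilon/3$.

By~\eqref{eq:joint}, drawing $\tau$ and then drawing from the resulting new model gives a sample from the current model. So after step 2 it suffices to sample from the final model. All of its parameters are at most
\[
(1-\delta)^{2^k}\le e^{-n-3/\varepsilon}\le2^{-n}\varepsilon/3 .
\]
A configuration that is constant on each component has weight one, and all other configurations together have weight at most $\varepsilon/3$. Hence step 3 is within distance $\varepsilon/3$ of the final model. We divide the last $\varepsilon/3$ among the calls to Lemma~\ref{lem:overlap}.

There are $k=O(\log(nm/\varepsilon))$ rounds. Squaring increases bit lengths by a total factor of $2^k$, which is polynomial in $nm/\varepsilon$, so each round is in RNC.
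\end{proof}

\section{Discussion and Open Problems}

Several questions remain.

\begin{itemize}
\item Can perfect matchings of nonbipartite planar graphs be sampled in RNC? This would also cover planar Ising models with couplings of both signs. Our reweighting relies on bipartiteness: it satisfies one equation at every black vertex by rescaling only at white vertices.
\item Does Theorem~\ref{thm:planar} extend to bounded genus? There the count in Lemma~\ref{lem:corners} is no longer tight, and a pruning with a noncontractible cycle may contain a matching.
\item Bipartite Pfaffian graphs are built from planar pieces and the Heawood graph by gluing along tight cuts and four-cycles~\cite{RST}. Can mimicking networks for these operations give an RNC sampler for the whole class?
\item Our algorithms use determinants and long numbers freely. Is there a sampler with polylogarithmic time whose total work is close to that of the sequential algorithms?
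\end{itemize}

\begin{thebibliography}{99}\small\itemsep 0pt

\bibitem{Auto} N. Anari, C. Baronio, CJ Chen, A. Haqi, F. Koehler, A. Li, and T.-D. Vuong. Parallel sampling via autospeculation. Preprint, 2025.

\bibitem{ABTV} N. Anari, C. Burgess, K. Tian, and T.-D. Vuong. Quadratic speedups in parallel sampling from determinantal distributions. SPAA 2023.

\bibitem{AGR} N. Anari, R. Gao, and A. Rubinstein. Parallel sampling via counting. STOC 2024.

\bibitem{AHSS} N. Anari, N. Hu, A. Saberi, and A. Schild. Sampling arborescences in parallel. ITCS 2021.

\bibitem{AHL} N. Anari, Y. Huang, T. Liu, T.-D. Vuong, B. Xu, and K. Yu. Parallel discrete sampling via continuous walks. STOC 2023.

\bibitem{AV} N. Anari and V. V. Vazirani. Planar graph perfect matching is in NC. FOCS 2018.

\bibitem{BH} H. L. Bodlaender and T. Hagerup. Parallel algorithms with optimal speedup for bounded treewidth. \emph{SIAM J. Comput.} 27, 1998.

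\bibitem{BdT} C. Boutillier and B. de Tili\`ere. Height representation of XOR-Ising loops via bipartite dimers. \emph{Electron. J. Probab.} 19, 2014.

\bibitem{CGGRT} A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, and T. Thierauf. Bipartite matching is in NC. Preprint, 2026. See also S. Kopparty and S. Saraf, arXiv:2607.15554.

\bibitem{CLYZ} X. Chen, H. Liu, Y. Yin, and X. Zhang. Efficient parallel Ising samplers via localization schemes. Preprint, 2025.

\bibitem{Csa} L. Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM J. Comput.} 5, 1976.

\bibitem{Cur} R. Curticapean. Counting perfect matchings in graphs that exclude a single-crossing minor. Preprint, 2014.

\bibitem{Dub} J. Dub\'edat. Exact bosonization of the Ising model. Preprint, 2011.

\bibitem{EV} D. Eppstein and V. V. Vazirani. NC algorithms for computing a perfect matching and a maximum flow in one-crossing-minor-free graphs. \emph{SIAM J. Comput.} 50, 2021. arXiv:1802.00084.

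\bibitem{JS} J. Ja'Ja' and J. Simon. Parallel algorithms in graph theory: planarity testing. \emph{SIAM J. Comput.} 11, 1982.

\bibitem{JVV} M. R. Jerrum, L. G. Valiant, and V. V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 1986.

\bibitem{Kas} P. W. Kasteleyn. Graph theory and crystal physics. In \emph{Graph Theory and Theoretical Physics}, Academic Press, 1967.

\bibitem{KPW} R. Kenyon, J. Propp, and D. B. Wilson. Trees and matchings. \emph{Electron. J. Combin.} 7, 2000.

\bibitem{KS} R. Kenyon and S. Sheffield. Dimers, tilings and trees. \emph{J. Combin. Theory Ser. B} 92, 2004.

\bibitem{LY} H. Liu and Y. Yin. Simple parallel algorithms for single-site dynamics. STOC 2022.

\bibitem{LP} L. Lov\'asz and M. D. Plummer. \emph{Matching Theory}. North-Holland, 1986.

\bibitem{MN} G. L. Miller and J. Naor. Flow in planar graphs with multiple sources and sinks. \emph{SIAM J. Comput.} 24, 1995.

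\bibitem{RS} N. Robertson and P. D. Seymour. Excluding a graph with one crossing. In \emph{Graph Structure Theory}, Contemp. Math. 147, 1993.

\bibitem{RST} N. Robertson, P. D. Seymour, and R. Thomas. Permanents, Pfaffian orientations, and even directed circuits. \emph{Ann. of Math.} 150, 1999.

\bibitem{San} P. Sankowski. NC algorithms for weighted planar perfect matching and related problems. ICALP 2018.

\bibitem{STW} S. Straub, T. Thierauf, and F. Wagner. Counting the number of perfect matchings in $K_5$-free graphs. \emph{Theory Comput. Syst.} 59, 2016.

\bibitem{Val} L. G. Valiant. Holographic algorithms. \emph{SIAM J. Comput.} 37, 2008.

\bibitem{Wil} D. B. Wilson. Determinant algorithms for random planar structures. SODA 1997.

\end{thebibliography}

\end{document}
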